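\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,hyperref,enumitem}

\newcommand\wt{\widetilde}
\newcommand\C{\mathbb{C}}
\newcommand\Hy{\mathbb{H}}
\newcommand\SL{\mathrm{SL}_2(\C)}
\newcommand\PSL{\mathrm{PSL}_2(\C)}
\newcommand\br[2]{\langle #1,#2\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{obs}[theorem]{Observation}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Meridian lengths of alternating links]{Meridian lengths of alternating links in the 3-sphere and in thickened surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $K$ be a hyperbolic alternating knot with $c$ crossings. We prove that the meridian on the maximal cusp of $K$ has length at most $2\cos(\pi/c)$. This confirms the conjectured upper bound of $2$. For cellular alternating links in thickened surfaces, we prove that the best possible bound is $2$ in genus one and $2\sqrt2$ over all higher genera. We also give applications to systoles and crossing numbers.
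\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $\Sigma$ be a closed, connected, orientable surface of genus $g$, and let $L\subset\Sigma\times I$ be a link with an alternating diagram $D\subset\Sigma$ that has $c$ crossings.\footnote{Here $I=[-1,1]$, and we write $\Sigma_+=\Sigma\times\{1\}$.} We take $D$ to be {\bf cellular}, meaning that its faces are disks, and {\bf reduced}, meaning that no disk in $\Sigma$ has boundary which meets $D$ in a single crossing point and nowhere else. Put
\[
M=\begin{cases}
S^3\setminus L&\text{if }g=0,\\
(\Sigma\times(-1,1))\setminus L&\text{if }g=1,\\
(\Sigma\times I)\setminus L&\text{if }g\geq2.
\end{cases}
\]
We assume throughout that $L$ is {\bf hyperbolic}: $M$ has a complete hyperbolic metric of finite volume in which $\partial M$ is totally geodesic. See \cite{menasco,adamsetal} for diagrammatic criteria.

A {\bf cusp system} consists of disjoint embedded horospherical neighborhoods in $\text{int}(M)$, one for each component of $L$. The {\bf meridian length} $m(L)$ is the supremum, over all cusp systems, of the length of the shortest meridian on the boundary of the system. For a knot in $S^3$, this is the usual length of the meridian on the maximal cusp.

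Every hyperbolic knot $K\subset S^3$ satisfies $m(K)\leq6$ \cite{agol,lackenby}, and there are knots with $m(K)$ arbitrarily close to $4$ \cite{purcell}. For alternating knots, Adams--Colestock--Fowler--Gillam--Katerman used the areas of the checkerboard surfaces to show that $m(K)\leq 3-6/c$ \cite{acfgk}, and we know of no better bound that applies to all of them. It has long been conjectured that the correct constant is $2$ (see \cite{acfgk,adamssurvey}), as is the case for 2-bridge knots \cite{adams2gen}. Our main result proves this conjecture, for links as well as knots:

\begin{theorem}\label{T:Sphere}
If a hyperbolic link $L\subset S^3$ has a reduced alternating diagram with $c$ crossings, then
\[m(L)\leq 2\cos(\pi/c)<2.\]
\end{theorem}

The same method applies in every genus:

\begin{theorem}\label{T:Surface}
If a hyperbolic link $L\subset\Sigma\times I$ has a reduced cellular alternating diagram with $c$ crossings, and $\Sigma$ has genus $g\geq1$, then
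\[m(L)\leq\min\left\{2\sqrt2,~2+\frac{4g-4}{c}\right\}.\]
\end{theorem}

We show in \textsection\ref{S:Sharp} that the constant $2$ cannot be lowered in genus zero or one, and that $2\sqrt2$ cannot be lowered in general. For comparison, Burton--Kalfagianni extended the area method to obtain the bound $3+(6g-6)/c$ for adequate knots of Turaev genus $g$ \cite{bk}.

We use Kindred's work on checkerboard surfaces in thickened surfaces. We need the following part of his main theorem, whose classical case goes back to Aumann \cite{aumann}.

\begin{theorem}[Theorem 1.1 of \cite{kindred}]\label{T:Kindred}
Both checkerboard surfaces of a reduced cellular alternating diagram on $\Sigma$ are $\pi_1$-injective in $(\Sigma\times I)\setminus L$.
\end{theorem}

Kindred cuts a supposed compressing disk along the other checkerboard surface, passes to an outermost piece, and finds that alternation leaves no room for that piece. Menasco's proof that closed incompressible surfaces in alternating link complements contain meridians has a similar shape \cite{menasco}. Our strategy is to run an extremal argument like Menasco's on horoballs. Each overarc of the diagram determines a horoball, and we pass to an outermost one. Alternation forces its overarc to pass over a crossing, and the Wirtinger relation at that crossing bounds the meridian. We now make this precise.

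\begin{definition}\label{D:setup}
Fix $0<m<m(L)$, and choose a cusp system, made of disjoint closed neighborhoods, on which every meridian has length exactly $m$. Identify $\pi_1M$ with a subgroup of $\PSL$, so that the cusp system lifts to a family $\mathcal H$ of disjoint horoballs in $\Hy^3$. Let $\wt D$ be the lift of $D$ to the universal cover $\wt\Sigma$ of $\Sigma$.\footnote{If $g=0$, then $\wt D=D$.}
\begin{enumerate}[label=(\alph*)]
\item An {\bf overarc} of $D$ or $\wt D$ is an arc which runs along the diagram from one undercrossing to the next. {\bf Underarcs} are defined in the same way using overcrossings.
\item The part of $M$ above the diagram has fundamental group $\pi_1\Sigma$, which injects into $\pi_1M$. Fix a lift of this part to $\Hy^3$. The lift is simply connected; using it as a basepoint and orienting $L$, we obtain for each overarc $\alpha$ of $\wt D$ a Wirtinger meridian $\mu_\alpha\in\pi_1M$. The {\bf horoball of $\alpha$} is the member $H_\alpha$ of $\mathcal H$ that $\mu_\alpha$ preserves.
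\item For $v,w\in\C^2$, write $\br vw=v_1w_2-v_2w_1$ and $T_v(w)=w+\br vw v$. Every parabolic element of $\PSL$ is represented by $T_v$ for some $v\neq0$, unique up to sign. The {\bf vector of $\alpha$} is the vector $v_\alpha$, defined up to sign, for which $T_{v_\alpha}$ represents $\mu_\alpha$.
\end{enumerate}
\end{definition}

\begin{obs}\label{O:Alt}
Since $D$ is alternating, each overarc passes over exactly one crossing. This gives a bijection between overarcs and crossings.
\end{obs}

We will deduce Theorems \ref{T:Sphere} and \ref{T:Surface} from this observation and the next two results.

\begin{prop}\label{P:Distinct}
Distinct overarcs of $\wt D$ have distinct horoballs.
\end{prop}

\begin{prop}\label{P:Vectors}
The vectors $v_\alpha$ have the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $\alpha\neq\beta$, then $|\br{v_\alpha}{v_\beta}|\geq m$.
\item If $\alpha$ passes over a crossing at which the overarcs $\beta$ and $\beta'$ end, then, for a suitable choice of the sign of $v_{\beta'}$,
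\begin{equation}\label{E:Wirt}
v_{\beta'}-v_\beta=kv_\alpha,\quad\text{where }k=\pm\br{v_\alpha}{v_\beta}\text{ and }|k|\geq m.
\end{equation}
\item If $A\in\SL$ represents $\gamma\in\pi_1\Sigma$, then $v_{\gamma\alpha}=\pm Av_\alpha$.
\end{enumerate}
\end{prop}

When $g=0$, the bound $m\leq2$ is now immediate: choose $\alpha$ with $\|v_\alpha\|$ largest, and apply the triangle inequality to \eqref{E:Wirt} at the crossing that $\alpha$ passes over. The proofs below refine this step and adapt it to positive genus.

\begin{rem}
Several of our tools are well known. Parabolic representations were studied by Riley \cite{riley}, and their description by vectors on the arcs of a diagram appears in \cite{ik}. The numbers $\br{v_\alpha}{v_\beta}$ are complex versions of Penner's $\lambda$-lengths \cite{penner,mathews}, and the numbers $k^{-2}$ are, up to sign, the crossing labels of Thistlethwaite--Tsvietkova \cite{tt}. For classical links, results close to Proposition \ref{P:Distinct} were obtained from nonpositively curved cubings in \cite{sy}. Choosing an overarc with an extreme label is also a familiar device for integer Fox colorings of alternating diagrams.
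\end{rem}

\section{Proofs of main results}\label{S:Proofs}

Let $E$ be the complement in $M$ of the interior of the cusp system, and view the checkerboard surfaces $B$ and $W$ as properly embedded in $E$. We recall the standard decomposition of $E$ along $B\cup W$; see \cite{hp20}. There are two pieces, $E_+$ above the diagram and $E_-$ below it. Because $D$ is alternating, $\partial B\cup\partial W$ cuts the cusp tori into quadrilaterals, four around each vertex, with sides alternately in $\partial B$ and $\partial W$. The piece $E_+$ contains one quadrilateral for each overarc, and $E_-$ contains one for each underarc.

\begin{proof}[Proof of Proposition \ref{P:Distinct}]
The surfaces $B$ and $W$ are connected, and we claim that they have negative Euler characteristic. If $g\geq1$, this holds because their fundamental groups surject onto $\pi_1\Sigma$, which is not cyclic. If $g=0$, each surface retracts onto a Tait graph of $D$, which has no vertex of degree one because $D$ is reduced. Were the Euler characteristic nonnegative, this graph would be a point or a cycle. Then $L$ would be the unknot or a $(2,c)$ torus link, and so would not be hyperbolic.

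Let $\wt E$ be the universal cover of $E$, and call each component of the preimage of $B$, or of the preimage of $W$, a {\it wall}. Every wall separates $\wt E$, because $\wt E$ is simply connected. By Theorem \ref{T:Kindred}, every wall is a universal cover of $B$ or $W$.

We claim that a wall meets each horosphere $\partial H$, $H\in\mathcal H$, in at most one line. Suppose instead that two boundary lines of a wall lie on $\partial H$. Their stabilizers in the deck group of the wall both preserve $H$, so they commute, since the stabilizer of $H$ in $\pi_1M$ is abelian. Yet, for a compact surface of negative Euler characteristic, the stabilizers of distinct boundary lines of the universal cover do not commute: in a hyperbolic structure with geodesic boundary they are generated by translations with distinct axes. This proves the claim.

Now let $\wt E_+$ be the lift of $E_+$ determined by Definition \ref{D:setup}(b). It is a universal cover of $E_+$, so it has one quadrilateral $Q_\alpha$ for each overarc $\alpha$ of $\wt D$, and $Q_\alpha\subset\partial H_\alpha$. Suppose that $\alpha\neq\beta$ but $H_\alpha=H_\beta=H$. The walls cut the plane $\partial H$ in the pattern of the square grid, and $Q_\alpha$ and $Q_\beta$ are distinct squares, so some grid line separates them. The wall containing this line meets $\partial H$ nowhere else. Therefore $Q_\alpha$ and $Q_\beta$ lie on opposite sides of that wall. This is impossible, because the interior of $\wt E_+$ is connected and meets no wall.
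\end{proof}

\begin{proof}[Proof of Proposition \ref{P:Vectors}]
Every $A\in\SL$ preserves $\br\cdot\cdot$, so
\begin{equation}\label{E:Conj}
AT_vA^{-1}=T_{Av}.
\end{equation}
Since $\mu_{\gamma\alpha}=\gamma\mu_\alpha\gamma^{-1}$, this gives (c).

For (a), use the upper half-space model, with coordinates $(z,t)$. The center of $H_\alpha$ is the point $[v_\alpha]\in\C P^1$. By Proposition \ref{P:Distinct}, $H_\alpha$ and $H_\beta$ are disjoint, so their centers are distinct. After applying an element of $\SL$, we may thus assume that $v_\alpha=(1,0)$ and $v_\beta=(0,\lambda)$, where $\lambda=\br{v_\alpha}{v_\beta}\neq0$. Then $\mu_\alpha$ is the translation $z\mapsto z+1$, and so $H_\alpha=\{t\geq1/m\}$. The matrix
\[\begin{bmatrix}0&-1/\lambda\\ \lambda&0\end{bmatrix}\]
takes $v_\alpha$ to $v_\beta$, and therefore conjugates $\mu_\alpha$ to $\mu_\beta$. Since all meridians have length $m$, it takes $H_\alpha$ to $H_\beta$. It sends $(0,t)$ to $(0,1/(|\lambda|^2t))$, so $H_\beta$ has Euclidean diameter $m/|\lambda|^2$. Disjointness now gives $m/|\lambda|^2\leq1/m$, which is (a).

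For (b), the Wirtinger relation reads $\mu_{\beta'}=\mu_\alpha^{\pm1}\mu_\beta\mu_\alpha^{\mp1}$. By \eqref{E:Conj}, we may take
\[v_{\beta'}=T_{v_\alpha}^{\pm1}(v_\beta)=v_\beta\pm\br{v_\alpha}{v_\beta}v_\alpha.\]
In view of (a), it remains to check that $\alpha\neq\beta$. Otherwise, some edge of $\wt D$ is a loop whose two ends are adjacent at the crossing. This loop separates $\wt\Sigma$, and the other two edge-ends at the crossing lie on the same side of it. Since $\wt D$ is connected, the opposite side is a face. Thus $D$ has a monogon face, contrary to the assumption that $D$ is reduced.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Sphere}]
The diagram $D\subset S^2$ is connected, hence cellular, because $L$ is nonsplit. Regard $D$ as a 4-regular graph; it has no loops, as we just saw. Every partition of its vertices into two nonempty sets is crossed by a positive even number of edges. This number cannot be two, or else $D$ would be a connected sum of two reduced alternating diagrams with crossings, and $L$ would not be prime \cite{menasco}. Hence it is at least four.

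Use Observation \ref{O:Alt} to identify the vertices of $D$ with its overarcs. Each edge of $D$ has exactly one end at an undercrossing. Therefore, as $\alpha$ ranges over the overarcs, with $\beta$ and $\beta'$ as in Proposition \ref{P:Vectors}(b), the pairs $\alpha\beta$ and $\alpha\beta'$ list each edge of $D$ exactly once.

Fix an overarc $\alpha_0$, and set $x_\alpha=|\br{v_{\alpha_0}}{v_\alpha}|$. Then $x_{\alpha_0}=0$, and every other $x_\alpha$ is positive. Write
\[N=\sum_\alpha x_\alpha^2\qquad\text{and}\qquad S=\sum_{\text{edges }\alpha\beta}(x_\alpha-x_\beta)^2.\]
Pairing \eqref{E:Wirt} with $v_{\alpha_0}$ gives $mx_\alpha\leq x_\beta+x_{\beta'}$. Multiply by $x_\alpha$ and sum over $\alpha$. Since $D$ is 4-regular, we obtain
\begin{equation}\label{E:Energy}
mN\leq\sum_{\text{edges }\alpha\beta}x_\alpha x_\beta=2N-\frac S2.
\end{equation}

We bound $S$ from below by a rearrangement, in the spirit of Fiedler's eigenvalue bound in terms of edge connectivity \cite{fiedler}. Number the vertices $0,\hdots,c-1$ so that their $x$-values are $0=y_0\leq y_1\leq\cdots\leq y_{c-1}$, and put $d_i=y_i-y_{i-1}\geq0$. For $1\leq i\leq c-1$, let $n_i$ count the edges from $\{0,\hdots,i-1\}$ to $\{i,\hdots,c-1\}$, so that $n_i\geq4$. For $1\leq i\leq c-2$, let $n'_i$ count the edges from $\{0,\hdots,i-1\}$ to $\{i+1,\hdots,c-1\}$. Vertex $i$ has degree four, so $n_i+n_{i+1}=4+2n'_i$, and thus $n_i'\geq2$.

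An edge between vertices $p<q$ contributes $(d_{p+1}+\cdots+d_q)^2$ to $S$. Expanding, and keeping only the terms $d_i^2$ and $d_id_{i+1}$, we find that
\[
\frac S2\geq 2\sum_{i=1}^{c-1}d_i^2+2\sum_{i=1}^{c-2}d_id_{i+1}
=d_1^2+\sum_{i=1}^{c-2}(y_{i+1}-y_{i-1})^2+d_{c-1}^2.
\]
The right side equals $\sum_{j=1}^c(z_j-z_{j-1})^2$, where
\[(z_0,\hdots,z_c)=(y_0,y_2,y_4,\hdots,y_3,y_1,y_0)\]
lists the even-indexed values in increasing order of index, then the odd-indexed values in decreasing order of index, and then $y_0$ again. Since $z_0=z_c=0$, this sum is the quadratic form in $z_1,\hdots,z_{c-1}$ whose matrix has $2$ on the diagonal, $-1$ next to the diagonal, and $0$ elsewhere. That matrix has eigenvalues $2-2\cos(j\pi/c)$ for $1\leq j\leq c-1$. Hence
\[\frac S2\geq\big(2-2\cos(\pi/c)\big)N.\]
With \eqref{E:Energy}, this gives $m\leq2\cos(\pi/c)$. The result follows, because $m<m(L)$ was arbitrary.
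\end{proof}

\begin{proof}[Proof of Theorem \ref{T:Surface}]
Again it suffices to bound $m$. By Observation \ref{O:Alt}, $\pi_1\Sigma$ acts freely on the overarcs of $\wt D$ with $c$ orbits.

Suppose first that $g=1$. Then $\pi_1\Sigma$ is the peripheral subgroup of the upper end of $M$, so its nontrivial elements are parabolics with a common fixed point $[p]$, and any matrix $A\in\SL$ representing one of them satisfies $Ap=\pm p$. By Proposition \ref{P:Vectors}(c), the numbers $x_\alpha=|\br p{v_\alpha}|$ are constant on orbits, and by Proposition \ref{P:Vectors}(a) they are not all zero. Choose $\alpha$ with $x_\alpha$ largest. At the crossing that $\alpha$ passes over, \eqref{E:Wirt} gives $mx_\alpha\leq x_\beta+x_{\beta'}\leq2x_\alpha$. Thus $m\leq2$.

Now suppose that $g\geq2$. We may assume that $m>2$. Let $\Pi\subset\Hy^3$ be the lift of $\Sigma_+$ that lies in $\wt E_+$. This is a geodesic plane, and all horoballs of $\mathcal H$ lie on one side of it. There is a unique Hermitian form $h$ on $\C^2$ of determinant $-1$ whose null lines make up the circle $\partial\Pi$ and whose positive lines make up the open disk $\Omega\subset\C P^1$ on that side. Write $h(v)=h(v,v)$. The group $\pi_1\Sigma$ preserves $\Omega$, so matrices in $\SL$ that represent its elements preserve $h$. Hence $h(v_\alpha)$ depends only on the orbit of $\alpha$.

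We claim that $h(v_\alpha)\geq m$ for every $\alpha$. Indeed, choose coordinates in which $v_\alpha=(1,0)$, so that $H_\alpha=\{t\geq1/m\}$. Since $\Pi$ misses $H_\alpha$, it is a hemisphere with some center $z_0$ and some radius $R\leq1/m$, and $\infty\in\Omega$. Then
\[h(v)=\frac{|v_1-z_0v_2|^2-R^2|v_2|^2}{R},\]
so $h(v_\alpha)=1/R\geq m$, as claimed.

Choose $\alpha$ for which $\eta=h(v_\alpha)$ is largest, and take $\beta$, $\beta'$, and $k$ as in \eqref{E:Wirt} at the crossing that $\alpha$ passes over. Put $w=v_\beta+v_{\beta'}$. The parallelogram law gives
\[|k|^2\eta+h(w)=2h(v_\beta)+2h(v_{\beta'})\leq4\eta.\]
On the other hand, $|\br{v_\alpha}w|=2|k|$, and $\det h=-1$, so the Gram determinant of $v_\alpha$ and $w$ is
\[\eta\,h(w)-|h(v_\alpha,w)|^2=-4|k|^2.\]
Hence $h(w)\geq-4|k|^2/\eta$, and so $|k|^2(1-4/\eta^2)\leq4$. Since $\eta\geq m>2$ and $|k|\geq m$, we may replace $|k|$ with $m$ here. Rearranging,
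\begin{equation}\label{E:Cosh}
m^2\leq4\left(1+\frac{m^2}{\eta^2}\right).
\end{equation}
As $\eta\geq m$, it follows that $m\leq2\sqrt2$.

For the other bound, define $r>0$ by $\sinh r=m/\eta$, so that \eqref{E:Cosh} reads $m\leq2\cosh r$. Give $\Omega$ its Poincar\'e metric. The distance $\delta$ between points $[v],[v']\in\Omega$ satisfies\footnote{In coordinates where $h(v)=|v_2|^2-|v_1|^2$, this is the usual formula $\sinh^2(\delta/2)=|z-z'|^2/\big((1-|z|^2)(1-|z'|^2)\big)$ for the unit disk.}
\[\sinh^2(\delta/2)=\frac{|\br v{v'}|^2}{h(v)h(v')}.\]
For the vectors of two distinct overarcs, the right side is at least $m^2/\eta^2$, by Proposition \ref{P:Vectors}(a) and the maximality of $\eta$. Therefore the open disks of radius $r$ about the points $[v_\alpha]$, as $\alpha$ ranges over all overarcs, are pairwise disjoint. They project to $c$ disjoint embedded disks in the hyperbolic surface $\Omega/\pi_1\Sigma$, which is isometric to $\Sigma_+$. Comparing areas,
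\[2\pi c(\cosh r-1)\leq4\pi(g-1).\]
Thus $m\leq2\cosh r\leq2+(4g-4)/c$.
\end{proof}

\section{Right-angled links and sharpness}\label{S:Sharp}

Next, we test the constants in our theorems against some known hyperbolic structures. Part (a) below is not new (see \cite{purcell}), but it comes from the same computation as the other parts.

\begin{prop}\label{P:Sharp}
There exist:
\begin{enumerate}[label=(\alph*)]
\item hyperbolic alternating knots in $S^3$ whose meridian lengths tend to $2$;
\item a link as in Theorem \ref{T:Surface} with $g=1$ and meridian length $2$; and
\item links as in Theorem \ref{T:Surface} whose meridian lengths tend to $2\sqrt2$.
\end{enumerate}
\end{prop}

\begin{proof}
For $n\geq3$, consider the tiling by regular $n$-gons, four at each vertex, of the sphere ($n=3$), the Euclidean plane ($n=4$), or the hyperbolic plane ($n\geq5$). Color its faces in checkerboard fashion. Take the quotient by a torsion-free, finite index subgroup of the group of symmetries that preserve orientation and colors. The coloring determines a reduced cellular alternating diagram on the quotient surface, and thus a link $L_n$. The link $L_3$ is the Borromean rings.

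The hyperbolic structure on the complement of $L_n$ has the following description; see \cite{thurston,ckp,acm}. Realize the tiling conformally on $\C P^1$, on $\C$, or on a round disk. Remove from $\Hy^3$ the half-space over the circumscribed disk of each tile. If $n\geq5$, remove also the half-space over the complement of the tiled disk. What remains is a right-angled polyhedron $P$ with a regular ideal $n$-gon for each tile. The link complement consists of two copies of the quotient of $P$, with corresponding $n$-gons glued by rotations through $\pm2\pi/n$.

Place horoballs at the vertices of the tiling, invariantly under all its symmetries, so that those at adjacent vertices are tangent. The distance between two of these horoballs increases with the distance between their centers in the tiling, and adjacent vertices are the closest pairs. Hence the horoballs have disjoint interiors. Each meets an incident $n$-gon in a horocyclic arc of length $s=2\cos(\pi/n)$, and the gluing maps match these arcs.

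Move one vertex to $\infty$, with horoball $\{t\geq1\}$. Its four incident faces become vertical and cut out a square of side $s$, whose corners are the adjacent vertices. Every other face of $P$ lies on a hemisphere whose boundary circle either lies in this square or has a diameter contained in one of its sides. Its radius is therefore at most $s/2<1$, so it misses the horoball. Thus, after any slight shrinking, our horoballs descend to a cusp system. By the Wirtinger relation, the meridian takes one corner of the square to the opposite corner. Therefore
\[m(L_n)\geq s\sqrt2=2\sqrt2\cos(\pi/n).\]
Together with Theorem \ref{T:Surface}, this proves (b), with $n=4$, and (c), with $n\to\infty$.

For (a), take $n=3$, so that $P$ is a regular ideal octahedron and $s=1$. Each component of $L_3$ corresponds to a pair of opposite vertices in each copy of $P$. In the coordinates above, the horoball opposite $\infty$ has diameter $1/2$. Discard the cusp neighborhoods of two components and expand the third. Its horoballs first touch at height $1/\sqrt2$, which is still above the nonvertical faces, and at that point its meridian has length $2$. Now perform $1/j$ and $-1/j$ surgery on the other two components. The resulting double twist knots $K_j$ are 2-bridge, hence alternating. By Thurston's hyperbolic Dehn surgery theorem \cite{thurston}, they are hyperbolic for large $j$, and their complements converge geometrically to that of $L_3$. Hence $\liminf m(K_j)\geq2$, and Theorem \ref{T:Sphere} gives $m(K_j)\to2$.
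\end{proof}

\section{Applications}\label{S:app}

Adams--Reid observed that a short meridian yields a short closed geodesic, by way of a product of two parabolics \cite{ar}. With Theorem \ref{T:Sphere}, their idea gives the following.

\begin{cor}\label{C:Systole}
The complement of every hyperbolic alternating link in $S^3$ contains a closed geodesic of length less than $2\operatorname{arccosh}(1+\sqrt2)<3.06$.
\end{cor}

\begin{proof}
The proof of Theorem \ref{T:Sphere} uses $m$ only as a lower bound for the numbers $|k|$ in \eqref{E:Wirt}. It therefore shows that some crossing has $0<|k|<2$. At that crossing, the matrices $T_{v_\alpha}T_{v_\beta}^{\pm1}$ have traces $2\mp k^2$. Choose the one whose trace is $2+\tau$ with $\operatorname{Re}\tau\leq0$. Since $0<|\tau|<4$, this trace is not $\pm2$. As $\pi_1M$ contains no elliptic elements, the chosen element is loxodromic. Its translation length $\ell$ satisfies
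\[4\cosh(\ell/2)=|\tau|+|\tau+4|<4+4\sqrt2.\qedhere\]
\end{proof}

Our theorems can also be read as bounds on crossing numbers. In the classical setting a long meridian forces many crossings, whereas in higher genus it forces few.

\begin{cor}\label{C:Crossing}
Let $D$ be a reduced cellular alternating diagram of a hyperbolic link $L$, with $c$ crossings, on a surface of genus $g$.
\begin{enumerate}[label=(\alph*)]
\item If $g=0$, then $c\geq\pi/\arccos(m(L)/2)$.
\item If $m(L)>2$, then $g\geq2$ and $c\leq(4g-4)/(m(L)-2)$.
\end{enumerate}
In particular, for each $g$ and each $\varepsilon>0$, only finitely many such diagrams, up to homeomorphism, represent links with $m(L)\geq2+\varepsilon$.
\end{cor}

\begin{proof}
Parts (a) and (b) are rearrangements of Theorems \ref{T:Sphere} and \ref{T:Surface}. The last statement follows because, up to homeomorphism, there are finitely many cellular diagrams with a given number of crossings.
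\end{proof}

We close with two questions that our method leaves open. In a nonalternating diagram, the outermost horoball may belong to an overarc that passes over no crossing, and then \eqref{E:Wirt} gives no bound. One can make any connected diagram alternating by moving it to its Turaev surface, but that surface is compressible in $S^3$, so the plane $\Pi$ used in the proof of Theorem \ref{T:Surface} is no longer available.

\begin{question}
Does $m(K)\leq2\sqrt2$ hold for every hyperbolic knot $K\subset S^3$ that is weakly generalized alternating in the sense of \cite{hp20}?
\end{question}

\begin{question}
Which cellular alternating links in the thickened torus have meridian length exactly $2$?
\end{question}

\end{document}
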